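\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\bu}{\bullet}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Which Trees Satisfy the Pach-Tardos Conjecture?\\
A Dichotomy for Connected 0--1 Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Ex(P,n)$ be the largest number of 1s in an $n\times n$ 0--1 matrix that avoids the pattern $P$. Pach and Tardos conjectured that $\Ex(P,n)\le n\log^{O(1)}n$ whenever $P$ represents a forest and, more strongly, that $\Ex(P,n)=O(n\log^{w-3}n)$, where $w$ is the number of 1s in $P$. Pettie and Tardos disproved this and asked which patterns do obey a polylogarithmic bound.

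\medskip

We answer the question for all connected patterns. Call $P$ \emph{doubly degenerate} if it can be cut into its columns, severing at most one row per cut, and also into its rows, severing at most one column per cut. We prove that a connected pattern with $w\ge3$ has $\Ex(P,n)=O(n\log^{w-3}n)$ if it is doubly degenerate, and $\Ex(P,n)\ge n2^{\Omega(\sqrt{\log n})}$ if it is not. Neither exponent can be improved in general. The upper bound comes from Brouwer's fixed point theorem, and the lower bound from graphs of large girth.

\medskip

We also show that disconnected patterns can fall inside this gap. The two-component forest $W$ below has $\Ex(W,n)=n2^{\Theta((\log\log n)^2)}$, an order of growth that is new to the theory.
\[
W=\left(\begin{array}{cccccccc}
\bu&&\bu&&&&&\\
&&&&\bu&&\bu&\\
&&&\bu&&&&\bu\\
\bu&&&&\bu&&&\bu\\
&\bu&&&&\bu&&
\end{array}\right).
\]
\end{abstract}

\section{Introduction}

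Forbidden 0--1 matrices were first studied as a tool in discrete geometry~\cite{Furedi90,BG91}. They have since been used to count permutations~\cite{MT04} and to analyze data structures~\cite{Pettie10}. In a typical application one encodes the objects of interest as the 1s of a matrix, finds a small acyclic pattern that cannot occur, and deduces that the number of objects is almost linear. F\"uredi and Hajnal~\cite{FH92} began the systematic study of how the resulting bound depends on the pattern. This paper determines which connected patterns give a bound within a polylogarithmic factor of linear.

\subsection{Patterns and Extremal Functions}

A 0--1 matrix $A$ \emph{contains} a pattern $P\in\{0,1\}^{k\times l}$, written $P\prec A$, if some $k\times l$ submatrix of $A$ has a 1 wherever $P$ does. Otherwise $A$ is \emph{$P$-free}. The \emph{weight} $\|A\|_1$ counts the 1s of $A$, and $\Ex(P,n)$ is the maximum weight of a $P$-free $n\times n$ matrix.

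Let $G(P)$ be the bipartite graph whose vertices are the rows and columns of $P$ and whose edges are its 1s. We call $P$ \emph{connected}, \emph{acyclic}, or a \emph{tree pattern} when $G(P)$ is connected, a forest, or a tree, respectively. A $k\times l$ tree pattern has weight $k+l-1$. If $G(P)$ has a cycle, dense graphs of large girth show that $\Ex(P,n)\ge n^{1+\Omega(1)}$.

We draw 1s as bullets and omit 0s. Logarithms are binary, $[n]=\{1,\dots,n\}$, and constants hidden by asymptotic notation may depend on the pattern.

\subsection{The Pach-Tardos Conjecture and Its Status}

Excluding an unordered forest leaves only $O(n)$ edges. Pach and Tardos proposed that ordering the vertices costs little more.

\begin{conjecture}[Pach and Tardos~\cite{PachTardos06}]\label{conj:PT}
Let $P$ be an acyclic pattern of weight $w\ge3$.
\begin{description}
\item[Weak Version.] $\Ex(P,n)=O(n\log^{C}n)$ for some $C=C(P)$.
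\item[Strong Version.] $\Ex(P,n)=O(n\log^{w-3}n)$.
\end{description}
\end{conjecture}

Their evidence was a short list of reductions, which delete suitably placed rows or columns of weight 1 at the cost of a factor $\log n$ each. Composition rules of Keszegh~\cite{Keszegh09} and Pettie~\cite{Pettie11b} supply further patterns with polylogarithmic bounds. Pettie~\cite{Pettie11a} showed that $C=1$ is not always enough, and Pettie and Tardos~\cite{PettieT24} showed that no absolute constant is.

Pettie and Tardos~\cite{PettieT25} then refuted both versions. They proved a lower bound of $n2^{\Omega(\sqrt{\log n})}$ for
\[
S_0=\left(\begin{array}{cccc}\bu&&\bu&\\ \bu&&&\bu\\ &\bu&&\bu\end{array}\right)
\qquad\text{and}\qquad
S_1=\left(\begin{array}{cccc}\bu&&&\bu\\ \bu&&\bu&\\ &\bu&&\bu\end{array}\right),
\]
and more generally for \emph{covering patterns}. In these, one row joins the first column to the last, the spans of the other rows cover its span, and the order of the rows is restricted. In the positive direction, Gishboliner and Li~\cite{GL26} recently proved that every acyclic pattern has $\Ex(P,n)\le n^{1+O(1/\log\log n)}$.

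Thus all acyclic patterns are almost linear, but only some of them satisfy Conjecture~\ref{conj:PT}. Pettie and Tardos~\cite[Section 4]{PettieT25} posed the problem of characterizing the class {\bfseries Polylog} of patterns that satisfy its weak version.

\subsection{Degenerate Patterns}

Our answer uses a notion of Kor\'andi, Tardos, Tomon, and Weidert~\cite{KTTW19}, who speak of horizontal and vertical degeneracy.

\begin{definition}
A \emph{column cut} of a pattern divides its columns into a nonempty prefix and a nonempty suffix. A row \emph{crosses} the cut if it has 1s on both sides, and the cut is \emph{thin} if at most one row crosses it. A pattern is \emph{column-degenerate} if it has only one column, or if it has a thin column cut for which the submatrices on both sides are column-degenerate. It is \emph{row-degenerate} if its transpose is column-degenerate, and \emph{doubly degenerate} if it is both.
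\end{definition}

Column-degenerate patterns are acyclic, since the first cut to separate the columns of a cycle would be crossed by two of its rows. Degeneracy passes to submatrices, so it can be tested in polynomial time by making thin cuts in any order.

Kor\'andi et al.\ proved that degeneracy in \emph{one} direction implies $\Ex(P,n)\le n2^{O(\log^{1-\delta}n)}$ for some $\delta=\delta(P)>0$. They also showed that $\Ex(S_0,n)\le n2^{O(\sqrt{\log n})}$. The patterns $S_0$ and $S_1$ are row-degenerate but have no thin column cut.

\subsection{New Results}

Our main result characterizes the connected members of {\bfseries Polylog} and shows that all other connected patterns miss the class by a wide margin.

\begin{theorem}\label{thm:main}
Let $P$ be a connected pattern of weight $w\ge 3$.
\begin{enumerate}
\item[(1)] If $P$ is doubly degenerate, then $\Ex(P,n)=O(n\log^{w-3}n)$.
\item[(2)] If $P$ is not doubly degenerate, then $\Ex(P,n)\ge n2^{\Omega(\sqrt{\log n})}$.
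\end{enumerate}
\end{theorem}

The exponent in (1) is exactly the one that Pach and Tardos predicted. Hence a connected pattern that satisfies the weak version of Conjecture~\ref{conj:PT} also satisfies the strong version.

Both exponents are best possible. For each $w\ge5$, Pettie and Tardos~\cite{PettieT25} give a two-row tree pattern of weight $w$ with extremal function $\Theta(n(\log n/\log\log n)^{w-3})$, and the bound in (2) is attained by $S_0$. Together with~\cite{GL26}, Theorem~\ref{thm:main} sorts the connected patterns into three well-separated classes.
\begin{itemize}
\item If $P$ is doubly degenerate, then $\Ex(P,n)\le n\log^{O(1)}n$.
\item If $P$ is any other tree pattern, then $n2^{\Omega(\sqrt{\log n})}\le\Ex(P,n)\le n^{1+o(1)}$.
\item If $P$ has a cycle, then $\Ex(P,n)\ge n^{1+\Omega(1)}$.
\end{itemize}
For example, consider the following two orderings of a path with eight edges.
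\[
Y_0=\left(\begin{array}{ccccc}&\bu&\bu&&\\ \bu&\bu&&&\\ \bu&&&&\bu\\ &&&\bu&\bu\end{array}\right),
\qquad
Y_1=\left(\begin{array}{ccccc}\bu&&&\bu&\\ \bu&&\bu&&\\ &&\bu&&\bu\\ &\bu&&&\bu\end{array}\right).
\]
None of the Pach-Tardos reductions applies to $Y_0$, but it is doubly degenerate, so $\Ex(Y_0,n)=O(n\log^5n)$. The pattern $Y_1$ contains no covering pattern, but it has no thin column cut, so $\Ex(Y_1,n)\ge n2^{\Omega(\sqrt{\log n})}$.

The dichotomy transfers to vertex-ordered graphs. Let $\Ex_<(H,n)$ be the maximum number of edges in an ordered graph on $n$ vertices with no ordered copy of $H$. For a tree $H$ this is quadratic unless one color class precedes the other. In that case $H$ is described by a tree pattern $P$, and $\Ex(P,\floor{n/2})\le \Ex_<(H,n)=O(\Ex(P,n)\log n)$; see~\cite{PachTardos06}.

\begin{corollary}
Let $H$ be a vertex-ordered tree with $w\ge3$ edges. If one color class precedes the other and the corresponding pattern is doubly degenerate, then $\Ex_<(H,n)=O(n\log^{w-2}n)$. Otherwise $\Ex_<(H,n)\ge n2^{\Omega(\sqrt{\log n})}$.
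\end{corollary}

One might expect the gap in Theorem~\ref{thm:main} to hold for all patterns. Our second result shows that it does not. The pattern $W$ in the abstract has two components, and both are doubly degenerate.

\begin{theorem}\label{thm:W}
$\Ex(W,n)=n2^{\Theta((\log\log n)^2)}$.
\end{theorem}

To our knowledge, this is the first pattern shown to lie strictly between {\bfseries Polylog} and $n2^{\Theta(\sqrt{\log n})}$. We do not characterize the disconnected members of {\bfseries Polylog}; see Section~\ref{sec:conclusion}.

\subsection{Related Results}

\paragraph{Classification.}
F\"uredi, Kostochka, Mubayi, and Verstra\"ete~\cite{FKMV20} characterized the ordered trees with a linear extremal function. For linear bounds, too, the disconnected case has proved much harder. Geneson and Pettie~\cite{GP26} list the sharp almost-linear bounds known for single patterns and add $n\log n/\log\log n$ to the list. Every function on their list is either $n2^{\Theta(\sqrt{\log n})}$ or at most $n\log^{O(1)}n$.

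\paragraph{Sources of the Methods.}
The construction for Theorem~\ref{thm:main}(2) builds on that of~\cite{PettieT25}, in which each row is a cube whose side length grows with the row index. We combine it with two graphs of large girth. The lower bound for $W$ starts from rectangular matrices of the kind studied in~\cite[Appendix A]{Pettie10}. Its upper bound splices together two copies of a pattern that use the same column blocks, as in~\cite{KTTW19}. Lemma~\ref{lem:fixed} is a variant of the Sperner-type lemmas for products of simplices due to van der Laan and Talman~\cite{LT82} and Freund~\cite{Freund86}, and we prove it with the map from Nash's equilibrium theorem~\cite{Nash51}. We know of no earlier use of such a lemma for forbidden matrices.

\subsection{Organization}

Section~\ref{sec:lower} proves the lower bounds of Theorems~\ref{thm:main} and~\ref{thm:W}, and Section~\ref{sec:upper} proves the upper bounds. The two sections are independent except for the elementary Lemma~\ref{lem:cut}. Section~\ref{sec:conclusion} lists open problems.

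\section{Lower Bounds}\label{sec:lower}

To prove Theorem~\ref{thm:main}(2) we build a dense matrix in which every small tree pattern is forced to have the following structure.

\begin{definition}\label{def:split}
A \emph{split} of a tree pattern $Q$ is a partition of its columns into nonempty intervals $I_1<\dots<I_t$, $t\ge2$, with an initial segment of them called \emph{left} and the rest \emph{right}, such that:
\begin{enumerate}
\item[(i)] Each row either has all its 1s in one interval, or has 1s in exactly two intervals, one left and one right. Rows of the second kind are \emph{bridges}.
\item[(ii)] The multigraph with the intervals as vertices and the bridges as edges is a tree. In particular it has no parallel edges.
\end{enumerate}
The split is \emph{increasing} if, of any two bridges with the same left interval, the upper one has the earlier right interval. It is \emph{decreasing} if the upper one always has the later right interval.
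\end{definition}

Our matrix forces an increasing split, so the same matrix turned upside down forces a decreasing split. We then show that a minimal non-degenerate tree pattern cannot have both.

\subsection{Cubes over Graphs of Large Girth}\label{sec:cubes}

We use the following consequence of the construction of Lazebnik and Ustimenko~\cite{LU95}. For every odd $g\ge3$ and every prime power $q$, there is a $q$-regular bipartite graph with $q^g$ vertices on each side and no cycle of length at most $g$. Fix an odd $g\ge3$ and an integer $b\ge1$, and put $M=2^{(2g+1)b}$.

\paragraph{The graph $\Gamma$.}
Take the graph above with $q=4^b$, and divide each vertex on one side into $2^b$ vertices of degree $2^b$. This does not decrease the girth. We obtain a bipartite graph $\Gamma$ with sides $[M]$ and $C$, where $|C|=M/2^b$, and with no cycle of length at most $g$. Name the $2^b$ neighbors of $s\in[M]$ as $\gamma(s,i)$, for $i\in\{0,1\}^b$. Order $C$ arbitrarily.

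\paragraph{The graph $H$.}
Take the graph above with $q=M$ and call it $H_0$. By K\H{o}nig's theorem it decomposes into $M$ perfect matchings, which we view as bijections $\mu_1,\dots,\mu_M\colon[M^g]\to[M^g]$. Let
\[
V=\{0,1\}\times[(b+1)M]\times[M^g],\qquad Z=[bM]\times[M^g],
\]
both ordered lexicographically. For each $s\in[M]$ and $a=(x,y)\in Z$, the graph $H$ on $V$ has an edge of \emph{color} $s$ whose left and right ends are
\[
v_0(s,a)=(0,x,y),\qquad v_1(s,a)=(1,x+s,\mu_s(y)).
\]
It has three properties.
\begin{description}
\item[(H1)] The color $s$ and either end of an edge determine $a$.
\item[(H2)] Any set of at most $g$ edges with distinct colors is a forest. Indeed, erasing the middle coordinate would turn a cycle among them into a closed walk in $H_0$ of length at most $g$ with no repeated edge.
\item[(H3)] If two edges with colors $s<s'$ have the same left end, then the edge of color $s$ has the earlier right end.
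\end{description}

\paragraph{The matrix.}
The rows of $A=A[g,b]$ are indexed by $[M]\times Z^b$ and its columns by $V^b\times C$, both in lexicographic order. Row $(s,a_1,\dots,a_b)$ has \emph{color} $s$, and its 1s lie in the $2^b$ columns
\[
\big(v_{i_1}(s,a_1),\dots,v_{i_b}(s,a_b),\gamma(s,i)\big),\qquad i=(i_1,\dots,i_b)\in\{0,1\}^b.
\]
There are $M|Z|^b$ rows and $(1+1/b)^bM|Z|^b$ columns. After padding with zeros, $A$ is an $N\times N$ matrix with
\begin{equation}\label{eq:size}
N=3M|Z|^b=2^{O(g^2b^2)},\qquad \|A\|_1=2^bN/3.
\end{equation}

\begin{lemma}\label{lem:forces}
Let $Q$ be a tree pattern with at least two columns and weight at most $g$. If $Q\prec A[g,b]$, then $Q$ has an increasing split.
\end{lemma}

\begin{proof}
Identify $Q$ with a copy in $A$. We first show that its rows have distinct colors. Sending each row to its color and each column to its last coordinate maps edges of $G(A)$ to edges of $\Gamma$. Two columns that have 1s in a common row have different images, by the definition of $\gamma$. Two rows that have 1s in a common column have different colors, by (H1). Hence a path in $G(Q)$ maps to a non-backtracking walk in $\Gamma$ of length at most $g$. Such a walk cannot repeat a vertex. As $Q$ is connected, its rows have distinct colors, and these increase from top to bottom.

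Let $u$ be the first coordinate in which the columns of $Q$ do not all agree. Some row of $Q$ has two 1s, so $u\le b$. Partition the columns of $Q$ by their $u$th coordinate. The classes are intervals, each associated with a vertex of $H$, and they are ordered as these vertices are. Call an interval left or right according to whether its vertex begins with 0 or 1.

Row $(s,a_1,\dots,a_b)$ can meet only the intervals of $v_0(s,a_u)$ and $v_1(s,a_u)$, which gives (i). The bridges correspond to at most $g$ edges of $H$ with distinct colors, so they form a forest by (H2). This forest is connected because $Q$ is, which gives (ii). The split is increasing by (H3).
\end{proof}

\subsection{Patterns That Are Not Degenerate}

\begin{lemma}\label{lem:cut}
A thin column cut of a tree pattern is crossed by exactly one row. The submatrices on its two sides are tree patterns once their zero rows are deleted.
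\end{lemma}

\begin{proof}
Some row crosses the cut, by connectivity. A path between two columns on the same side cannot visit a column on the other side, since it would use two different crossing rows.
\end{proof}

Call a pattern \emph{thick} if it has at least two columns and no thin column cut. By Lemma~\ref{lem:cut} and induction on the number of columns, every tree pattern that is not column-degenerate contains a thick tree pattern.

\begin{lemma}\label{lem:minimal}
Let $Q$ be a thick tree pattern that contains no thick tree pattern of smaller weight. Then $Q$ does not have both an increasing split and a decreasing split.
\end{lemma}

\begin{proof}
Consider any split $I_1<\dots<I_t$ of $Q$, and let $T$ be its tree of intervals. The interval $I_1$ is left and $I_t$ is right. Neither the cut after $I_1$ nor the cut before $I_t$ is thin, so both intervals have degree at least 2 in $T$. We can therefore extend the path between them by one edge at each end, obtaining a path
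\begin{equation}\label{eq:path}
J,\ I_1,\ \dots,\ I_t,\ J'
\end{equation}
in $T$. Here $J$ is right and $J'$ is left, so $I_1<J'<J<I_t$.

Let $\rho$ be the bridge joining $J$ to $I_1$, and $\rho'$ the bridge joining $I_t$ to $J'$. Choose a column of $J$ with a 1 in $\rho$ and a column of $J'$ with a 1 in $\rho'$, and let
\begin{equation}\label{eq:Qpath}
c_0,\ \rho_1,\ c_1,\ \rho_2,\ \dots,\ \rho_d,\ c_d
\end{equation}
be the path in $G(Q)$ from the first to the second. It uses no row twice, so the intervals it visits form a walk in $T$ with no repeated edge. Thus it visits exactly the intervals in~\eqref{eq:path}, in that order, each in a single run. In particular it passes from $J$ to $I_1$ through $\rho$. Since $c_0$ is adjacent to $\rho$ and $G(Q)$ is a tree, $\rho_1=\rho$ and $c_1\in I_1$. Likewise $c_{d-1}\in I_t$. Consequently $d\ge3$ and
\[
c_1<c_d<c_0<c_{d-1}.
\]

The pattern formed by the path~\eqref{eq:Qpath} alone is thick. Indeed, if one of its column cuts has $c_0$ and $c_d$ on the same side, then the path crosses it a positive even number of times. If the cut separates them, then $c_0,c_1,c_{d-1},c_d$ lie on alternating sides and the path crosses it at least three times. By minimality, $G(Q)$ is this path.

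It follows that the labeling in~\eqref{eq:Qpath} does not depend on the split, because $c_0$ is the later of the two ends of $G(Q)$. Let $c_1,\dots,c_i$ be the run in $I_1$. Then $c_{i+1}$ lies in a right interval, so $c_1,\dots,c_i<c_d<c_{i+1}$. This shows that $i$ does not depend on the split either.

The rows $\rho_1$ and $\rho_{i+1}$ are bridges with left interval $I_1$. Their right intervals are distinct and contain $c_0$ and $c_{i+1}$, respectively. Hence the statement
\[
\text{``$\rho_1$ is above $\rho_{i+1}$ if and only if $c_0<c_{i+1}$''}
\]
is true if the split is increasing and false if it is decreasing. This statement depends only on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
If $P$ has a cycle then $\Ex(P,n)\ge n^{1+\Omega(1)}$, so assume that $P$ is a tree pattern. After transposing if necessary, it is not column-degenerate. Let $Q\prec P$ be a thick tree pattern of least weight, and fix an odd $g\ge w$.

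If $Q$ has no increasing split, then $A[g,b]$ is $Q$-free for every $b$, by Lemma~\ref{lem:forces}. Otherwise $Q$ has no decreasing split, by Lemma~\ref{lem:minimal}. Reversing the order of the rows exchanges the two kinds of split, so in this case $A[g,b]$ turned upside down is $Q$-free.

Given a large $n$, take the largest $b$ for which $N\le n$ in~\eqref{eq:size}, so that $b=\Omega(\sqrt{\log n}/g)$. Place $\floor{n/N}$ copies of the $Q$-free matrix along the diagonal of an $n\times n$ matrix. Since $Q$ is connected, the result is $Q$-free and hence $P$-free. Its weight is at least $2^bn/6$.
\end{proof}

\subsection{The Lower Bound for $W$}

Fix a positive integer $D$. A \emph{colored matrix} is a 0--1 matrix whose rows have colors in $[D]$, non-decreasing from top to bottom, such that the 1s in each column lie in rows of distinct colors. It is \emph{strongly $W$-free} if it avoids $W$ however the rows of each color are ordered among themselves.

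\begin{lemma}\label{lem:base}
For each $m\ge1$ there is a colored matrix $B_m$ with $(2m-1)D^{m-1}$ columns, $D^{m-1}$ rows of each color, and $m$ 1s per row, that has the following property.
\begin{description}
\item[$(*)$] If rows $\beta,\beta'$ with colors $s<s'$ both have a 1 in column $c$, then every 1 of $\beta'$ to the right of $c$ strictly precedes every 1 of $\beta$ to the right of $c$.
\end{description}
In particular, two rows of $B_m$ share at most one column.
\end{lemma}

\begin{proof}
Let $B_1$ be the $D\times1$ all-1 matrix. For $m\ge2$, number the rows of each color in $B_{m-1}$ by $\rho\in[D^{m-2}]$. Place $D$ copies of $B_{m-1}$ from left to right, on disjoint sets of rows. Before all of them insert new columns indexed by $[2D]\times[D^{m-2}]$. Give the $\rho$th row of color $s$ in the $x$th copy a 1 in the new column $(x+s,\rho)$, and sort the rows by color.

Two different rows that share a new column have the same $\rho$ and satisfy $x+s=x'+s'$. So their colors differ, and the one with the larger color has all its other 1s in an earlier copy. This proves $(*)$ for new columns. For old columns it holds by induction.
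\end{proof}

The next lemma multiplies the number of 1s per row by $m$ while roughly squaring the size of the matrix.

\begin{lemma}\label{lem:compose}
Let $m\ge2$, and let $A$ be a strongly $W$-free colored matrix with $N$ columns, $R$ rows of each color, and $k\ge1$ 1s per row. Then there is a strongly $W$-free colored matrix $A^+$ whose corresponding parameters satisfy
\[
k^+=mk,\qquad R^+\le 2mD^{m-1}R^2,\qquad N^+/R^+\le 2m\cdot N/R.
\]
\end{lemma}

\begin{proof}
Choose a prime $p$ with $mR\le p\le 2mR$, and order $\mathbb Z_p$ arbitrarily. The columns of $A^+$ are the triples $(c,x,a)$ in lexicographic order, where $c$ is a column of $B_m$, $x\in\mathbb Z_p$, and $a$ is a column of $A$. The interval of columns with a fixed $(c,x)$ is a \emph{cluster over $c$}.

Let $\beta$ be a row of $B_m$ with color $s$ and with 1s in columns $c_1<\dots<c_m$. For each $\rho\in[R]$ and $x\in\mathbb Z_p$, create a row $(\beta,\rho,x)$ of color $s$. In each of the clusters $(c_j,x+j\rho)$, $j\in[m]$, it is a copy of the $\rho$th row of color $s$ in $A$, and elsewhere it is zero. Then $k^+=mk$, $R^+=D^{m-1}pR$, and $N^+=(2m-1)D^{m-1}pN$, which gives the stated bounds.

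A given row of $A$ is copied at most once into a given cluster: its color determines $\beta$ and $j$, and then $\rho$ determines $x$. So the nonzero rows of a cluster are distinct rows of $A$, with their original colors. It follows that $A^+$ is a colored matrix and that no cluster contains $W$, however ties between rows are broken. We need two more facts.

\medskip
\emph{(a) Two different rows meet at most one common cluster.}
Let the rows be $(\beta,\rho,x)$ and $(\beta',\rho',x')$. If $\beta\ne\beta'$, then $\beta$ and $\beta'$ share at most one column, and each row of $A^+$ meets at most one cluster over that column. If $\beta=\beta'$ and $x+j\rho=x'+j\rho'$ in $\mathbb Z_p$ for two values of $j$, then $\rho=\rho'$ and $x=x'$, since $p\ge\max\{m,R\}$ is prime.

\medskip
\emph{(b) Let $z<z'<z''$ be columns. If one row has 1s in $z,z'$ and a lower row has 1s in $z,z''$, then $z$ and $z'$ are in the same cluster.}
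The two rows share a column, so their colors satisfy $s<s'$. Let $z,z',z''$ lie over $c,c',c''$. If $z'$ is outside the cluster of $z$, then so is $z''$. Each of the rows meets only one cluster over $c$, so $c',c''>c$. Now $(*)$ gives $c''<c'$, contradicting $z'<z''$.

\medskip
Suppose that $A^+$ contains $W$ in the following rows and columns.
\[
\begin{array}{c|cccccccc}
&z_1&z_2&z_3&z_4&z_5&z_6&z_7&z_8\\\hline
r_1&\bu&&\bu&&&&&\\
r_2&&&&&\bu&&\bu&\\
r_3&&&&\bu&&&&\bu\\
r_4&\bu&&&&\bu&&&\bu\\
r_5&&\bu&&&&\bu&&
\end{array}
\]
By (b) applied to $r_1,r_4$, one cluster contains $z_1,z_2,z_3$. By (b) applied to $r_2,r_4$, one cluster contains $z_5,z_6,z_7$. Rows $r_4$ and $r_5$ meet both clusters, so by (a) they are the same cluster, which therefore contains $z_1,\dots,z_7$. Rows $r_3$ and $r_4$ meet this cluster and also the cluster of $z_8$. By (a) again, the whole copy lies in one cluster, a contradiction.
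\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:W}]
For $t\ge1$ put $m=2^t$ and $D=(2m)^t$. Start with the $D\times1$ all-1 matrix, for which $N_0=R_0=k_0=1$, and apply Lemma~\ref{lem:compose} $t$ times. The result has $DR_t$ rows, at most $(2m)^tR_t=DR_t$ columns, and $m^t=2^{t^2}$ 1s per row. Since $2m\le D$, we have $D^mR_{i+1}\le(D^mR_i)^2$ at every step. Hence
\[
DR_t\le D^mR_t\le D^{m2^t}=2^{t(t+1)4^t}.
\]
Given a large $n$, take the largest $t$ with $t(t+1)4^t\le\log n$, so that $t=(\frac12-o(1))\log\log n$. Place $\floor{n/(DR_t)}$ copies of the matrix along the diagonal of an $n\times n$ matrix. The fourth row of $W$ joins its first and last columns, so any occurrence of $W$ would lie within one copy. Therefore
\[
\Ex(W,n)\ge 2^{t^2}n/2=n2^{(1/4-o(1))(\log\log n)^2}.\qedhere
\]
\end{proof}

\section{Upper Bounds}\label{sec:upper}

We prove Theorem~\ref{thm:main}(1) in a slightly stronger form, which is needed for $W$. Suppose that the columns of a matrix are partitioned into intervals, called \emph{groups}. A copy of a pattern is \emph{spread} if its columns lie in distinct groups.

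\begin{theorem}\label{thm:spread}
Let $P$ be a doubly degenerate tree pattern with $k\ge2$ rows, $l\ge2$ columns, and weight $w=k+l-1$. Let $L\ge1$ be an integer, and let $A$ be an $m\times n$ matrix, $m,n\le2^L$, whose columns are grouped so that no row has two 1s in the same group. If $A$ has no spread copy of $P$, then
\[
\|A\|_1\le 2^{w^2}(L+1)^{w-3}(m+n).
\]
\end{theorem}

Taking each column to be its own group gives Theorem~\ref{thm:main}(1) for $k,l\ge2$. A connected pattern with a single row or column clearly has $\Ex(P,n)=O(n)$.

\subsection{Structure of the Proof}

Consecutive 1s in a row or column of $P$ form a \emph{link}. Degeneracy lets us rank the links so that the rows and columns fall into the right order whenever higher-ranked links are embedded at larger scales. We do not know in advance which scales will work in $A$, so we try all of them.
\begin{description}
\item[Step 1.] Divide the $L$ horizontal scales among the $l-1$ horizontal links, and the $L$ vertical scales among the $k-1$ vertical links. Such a \emph{schedule} has $(l-2)+(k-2)=w-3$ free parameters.
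\item[Step 2.] For each schedule, try to embed $P$. If this fails, every 1 of $A$ can be labeled with a link at which it gets stuck.
\item[Step 3.] Fix a 1 of $A$ and vary the schedule. By Brouwer's theorem, there is a schedule near which this 1 gets stuck at every horizontal link or at every vertical link, apart from links that were given no scales.
\item[Step 4.] For each schedule, only $O(1)$ 1s per row are of the first kind, and only $O(1)$ per column are of the second.
\end{description}

\subsection{The Proof}

A \emph{horizontal link} of $P$ is a pair of 1s in one row with no 1 between them. \emph{Vertical links} are defined in the same way for columns. There are $w-k=l-1$ horizontal links and $w-l=k-1$ vertical links. These $w-1$ links connect the $w$ 1s of $P$, so they form a tree on them. In the next lemma we regard a horizontal link as an edge between two columns.

\begin{lemma}\label{lem:rank}
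The horizontal links of a column-degenerate tree pattern can be listed as $h_1,\dots,h_{l-1}$ with the following property. For any two columns $c<c'$ there is a $j$ such that $c$ is joined to the left end of $h_j$, and $c'$ to its right end, by possibly empty paths of links from $\{h_1,\dots,h_{j-1}\}$.
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=1$ being vacuous. Take a thin cut with column-degenerate sides. By Lemma~\ref{lem:cut}, exactly one link $h$ crosses it, and both sides are tree patterns after deleting zero rows. List the links of the left side by induction, then those of the right side, and finally $h$. Pairs $c<c'$ on the same side are handled by induction. For pairs on opposite sides take $h_j=h$, since the links of each side connect its columns.
\end{proof}

Fix such a list for $P$, and a corresponding list $v_1,\dots,v_{k-1}$ of its vertical links.

Number the column groups of $A$ by $0,1,2,\dots$ from left to right. For an integer $0\le x\le L$, an \emph{$x$-block} of columns is the union of the groups $i$ with a common value of $\floor{i/2^x}$. Thus the 0-blocks are the groups, there is only one $L$-block, and each $(x+1)$-block is a union of at most two $x$-blocks. Blocks of rows are defined in the same way, with each row as its own group. No column has two 1s in the same row group, so rows and columns play symmetric roles from now on.

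\begin{definition}[Schedules]
A \emph{schedule} is an integer vector $\theta=(x_0,\dots,x_{l-1};y_0,\dots,y_{k-1})$ with
\begin{equation}\label{eq:schedule}
0=x_0\le x_1\le\dots\le x_{l-1}=L,\qquad 0=y_0\le y_1\le\dots\le y_{k-1}=L.
\end{equation}
Two 1s of $A$ \emph{realize} $h_j$ under $\theta$ if they lie in the same row and the same $x_j$-block of columns, but in different $x_{j-1}$-blocks. The left 1 plays the left end of $h_j$, and the right 1 plays its right end. Realizations of $v_j$ are defined symmetrically, using a common column and the $y_j$- and $y_{j-1}$-blocks of rows.

A schedule $\theta'$ is a \emph{neighbor} of $\theta$ if every coordinate of $\theta'-\theta$ is 0 or 1.
\end{definition}

There are at most $(L+1)^{w-3}$ schedules, and each has at most $2^{w-3}$ neighbors, including itself.

\begin{lemma}\label{lem:embed}
Fix a schedule. Suppose that $\varphi$ maps the 1s of $P$ to 1s of $A$ so that every link is realized by the images of its ends, each playing its own end. Then $A$ has a spread copy of $P$.
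\end{lemma}

\begin{proof}
The 1s in a row of $P$ are connected by horizontal links, so their images share a row of $A$. The same holds for columns. Thus $\varphi$ induces maps on rows and on columns.

Let $c<c'$ be columns of $P$, and take $j$ from Lemma~\ref{lem:rank}. For $i<j$, the image of $h_i$ lies within one $x_i$-block, and hence within one $x_{j-1}$-block. So $\varphi(c)$ and $\varphi(c')$ lie in the same $x_{j-1}$-blocks as the images of the left and right ends of $h_j$, respectively. Therefore the group of $\varphi(c)$ strictly precedes the group of $\varphi(c')$. The same argument shows that $\varphi$ is strictly increasing on rows.
\end{proof}

\begin{lemma}\label{lem:label}
Suppose that $A$ has no spread copy of $P$. For every schedule $\theta$, each 1 of $A$ can be labeled with a link so that, for every link $\lambda$, no two 1s labeled $\lambda$ realize $\lambda$ under $\theta$.
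\end{lemma}

\begin{proof}
Root the tree of links at any 1 of $P$. Order the links as $\lambda_1,\dots,\lambda_{w-1}$ so that the parent end of each $\lambda_i$ is either the root or the child end of an earlier link. Let $E_{w-1}$ be the set of all 1s of $A$. For $i=w-1,\dots,1$, let $E_{i-1}$ consist of those $e\in E_i$ for which there is an $e'\in E_i$ such that $e,e'$ realize $\lambda_i$, with $e$ playing the parent end.

Suppose that $E_0\ne\emptyset$. Map the root into $E_0$ and process $\lambda_1,\dots,\lambda_{w-1}$ in turn. When we reach $\lambda_i$, all images chosen so far lie in $E_{i-1}$, so we can map its child end into $E_i$ in a way that realizes $\lambda_i$. Lemma~\ref{lem:embed} then gives a spread copy of $P$, a contradiction.

Hence $E_0=\emptyset$. Give the members of $E_i\setminus E_{i-1}$ the label $\lambda_i$. If two of them realized $\lambda_i$, the one playing the parent end would belong to $E_{i-1}$.
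\end{proof}

The labelings for different schedules need not be related in any way. The next lemma applies regardless.

\begin{lemma}\label{lem:fixed}
Let $\ell$ be any function from schedules to links. Then there is a schedule $\theta=(x;y)$ for which at least one of the following holds.
\begin{description}
\item[(Hor)] For every $j$ with $x_{j-1}<x_j$, some neighbor $\theta'$ of $\theta$ has $\ell(\theta')=h_j$.
\item[(Ver)] For every $j$ with $y_{j-1}<y_j$, some neighbor $\theta'$ of $\theta$ has $\ell(\theta')=v_j$.
\end{description}
\end{lemma}

\begin{proof}
Let $\Delta$ be the compact convex set of \emph{real} vectors satisfying~\eqref{eq:schedule}. A point $z\in\Delta$ is specified by its gaps $d_{h_j}(z)=x_j-x_{j-1}$ and $d_{v_j}(z)=y_j-y_{j-1}$, which are nonnegative and sum to $L$ in each direction. For each link $\lambda$ define the continuous function
\[
f_\lambda(z)=\sum_{\theta':\ \ell(\theta')=\lambda}\max\{0,\,1-\|z-\theta'\|_\infty\},
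\]
and put $F_h=\sum_jf_{h_j}$ and $F_v=\sum_jf_{v_j}$. Rounding each coordinate of $z$ down gives a schedule $\floor z$ at distance less than 1 from $z$. So $F_h+F_v>0$ throughout $\Delta$.

Map $z$ to the point whose gaps are
\[
L\cdot\frac{d_{h_j}(z)+f_{h_j}(z)}{L+F_h(z)}
\qquad\text{and}\qquad
L\cdot\frac{d_{v_j}(z)+f_{v_j}(z)}{L+F_v(z)}.
\]
These are nonnegative and sum to $L$ in each direction, so this is a continuous map from $\Delta$ to itself. By Brouwer's theorem it has a fixed point $z$. Assume that $F_h(z)>0$; the case $F_v(z)>0$ is symmetric and gives (Ver). The fixed point equations say that
\[
L\,f_{h_j}(z)=d_{h_j}(z)\,F_h(z)\qquad\text{for all }j.
\]
Let $\theta=\floor z$. If $x_{j-1}<x_j$ in $\theta$, then $d_{h_j}(z)>0$, and hence $f_{h_j}(z)>0$. So some schedule $\theta'$ with $\ell(\theta')=h_j$ satisfies $\|z-\theta'\|_\infty<1$. Any such $\theta'$ is a neighbor of $\theta$, so (Hor) holds.
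\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
For each schedule $\theta$, fix a labeling $\ell_\theta$ from Lemma~\ref{lem:label}. For each 1-entry $e$ of $A$, apply Lemma~\ref{lem:fixed} to the function $\theta\mapsto\ell_\theta(e)$, obtaining a schedule $\theta=(x;y)$. If (Hor) holds, assign $e$ a \emph{horizontal signature}. It consists of $\theta$ together with, for each $j$ with $x_{j-1}<x_j$, a neighbor of $\theta$ under which $e$ has label $h_j$. Otherwise (Ver) holds, and we assign $e$ the analogous \emph{vertical signature}. There are at most $(L+1)^{w-3}2^{(w-3)(l-1)}$ horizontal signatures.

Let $S$ be the set of 1s in a given row that have a given horizontal signature, with schedule $\theta=(x;y)$. We claim that for each $j\in[l-1]$, the members of $S$ in any one $x_j$-block meet at most two $x_{j-1}$-blocks.

This is trivial if $x_{j-1}=x_j$. Otherwise the signature names a neighbor $\theta'=(x';y')$ under which all of $S$ has label $h_j$. Since $x'_j\ge x_j$, the 1s in question lie in one $x'_j$-block. No two of them realize $h_j$ under $\theta'$, so they lie in one $x'_{j-1}$-block. Since $x'_{j-1}\le x_{j-1}+1$, the claim follows.

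Applying the claim for $j=l-1,\dots,1$ shows that $S$ meets at most $2^{l-1}$ groups, so $|S|\le2^{l-1}$. Each row therefore has at most
\[
(L+1)^{w-3}\,2^{(w-2)(l-1)}\le 2^{w^2}(L+1)^{w-3}
\]
1s with horizontal signatures. By symmetry, each column has at most $2^{w^2}(L+1)^{w-3}$ 1s with vertical signatures. Every 1 of $A$ has a signature, and the theorem follows.
\end{proof}

\subsection{The Upper Bound for $W$}

Merging the last two rows of $W$ gives a tree pattern of weight 11:
\[
U=\left(\begin{array}{cccccccc}
\bu&&\bu&&&&&\\
&&&&\bu&&\bu&\\
&&&\bu&&&&\bu\\
\bu&\bu&&&\bu&\bu&&\bu
\end{array}\right).
\]
It is column-degenerate, as one sees by cutting after columns $3,2,1,4,7,6,5$ in that order. It is row-degenerate, as one sees by cutting off the rows from top to bottom. So Theorem~\ref{thm:spread} applies to $U$ with $w-3=8$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:W}]
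Let $A$ be a $W$-free $n\times n$ matrix. After padding with zeros we may assume that $n=2^L$, with $L\ge2$. Put $L_0=L$ and $L_{i+1}=\floor{8L_i/9}$, and let $T=O(\log L)$ be the first index with $L_T=0$. At \emph{level $i$}, divide the columns into consecutive \emph{slabs} of width $2^{L_i}$. Let $M_i$ count the pairs of a row and a level-$i$ slab whose intersection contains a 1. Then $M_0\le n$ and $M_T=\|A\|_1$.

Fix $i<T$ and a level-$i$ slab $J$ with $m_J$ nonzero rows. Use the level-$(i+1)$ slabs inside $J$ as groups. Their number is $K=2^{L_i-L_{i+1}}\le2|J|^{1/9}$. Form an $m_J\times|J|$ matrix $A_J$ by keeping a single 1 in each nonzero intersection of a row and a group. Then $\sum_Jm_J=M_i$ and $\sum_J\|A_J\|_1=M_{i+1}$.

Call a row of $A_J$ \emph{special} if it is the bottom row of a spread copy of $U$. Suppose that two rows $r<r'$ are the bottom rows of spread copies that use the same eight groups. Delete the second and sixth columns of the first copy, and replace them by the corresponding columns of the second copy, with their 1s in row $r'$. The eight columns still lie in the same eight groups, so they are in the right order, and we obtain a copy of $W$.

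Hence there are at most $K^8$ special rows, and together they hold at most $K^9\le2^9|J|$ 1s. Deleting them destroys all spread copies of $U$. By Theorem~\ref{thm:spread}, $\|A_J\|_1\le CL^8(m_J+|J|)$ for an absolute constant $C\ge1$. Summing over $J$ gives
\[
M_{i+1}\le CL^8(M_i+n).
\]
It follows that $\|A\|_1=M_T\le(2CL^8)^Tn=n2^{O((\log\log n)^2)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The main remaining problem is to characterize the disconnected members of {\bfseries Polylog}. By Theorem~\ref{thm:main}, it is sufficient that the pattern be contained in a doubly degenerate tree pattern, and it is necessary that each component be doubly degenerate. Theorem~\ref{thm:W} shows that the necessary condition is not sufficient, and that any gap theorem for all patterns must allow the growth rate of $W$. We propose two such statements.

\begin{conjecture}
Let $P$ be any pattern.
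\begin{description}
\item[Weak Form.] Either $\Ex(P,n)\le n2^{(\log\log n)^{O(1)}}$ or $\Ex(P,n)\ge n2^{(\log n)^{\Omega(1)}}$.
\item[Strong Form.] Either $\Ex(P,n)\le n2^{O((\log\log n)^2)}$ or $\Ex(P,n)\ge n2^{\Omega(\sqrt{\log n})}$.
\end{description}
\end{conjecture}

For tree patterns, the remaining questions concern the two sides of the gap. On the upper side, the bound $n2^{O(\sqrt{\log n})}$ that Pettie and Tardos~\cite{PettieT25} conjectured for all acyclic patterns would make Theorem~\ref{thm:main}(2) sharp for every tree pattern to which it applies. On the lower side, the exponent $w-3$ is optimal for each weight but not for each pattern, since arbitrarily large tree patterns can be linear. Does every doubly degenerate tree pattern of weight at least 3 have $\Ex(P,n)=n(\log n)^{C+o(1)}$ for an integer $C$, and can $C$ be computed from the thin cuts of $P$?

\end{document}
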